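\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rec}[thm]{Recollection}

\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\DI}{DI}

\begin{document}
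\title{The classification of simple $2$-fusion systems with a large torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The only simple $2$-compact group which does not come from a compact Lie group is $\DI(4)$. Solomon's conjecture is the finite counterpart of this theorem: the only simple saturated $2$-fusion systems which do not come from finite groups should be the Benson-Solomon systems, the finite forms of $\DI(4)$. We prove the conjecture for all fusion systems with a large torus, by which we mean a weakly closed abelian subgroup of exponent greater than $2^{10}$. A simple system with such a subgroup is either the fusion system of a group of Lie type in odd characteristic or a Benson-Solomon system. Nothing is assumed about rank, order, or centralizers. The main step is to construct roots, and to show that they control fusion of fourth powers in the torus.
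\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Homotopical group theory has a connected half and a finite half. The connected half is governed by roots: connected $p$-compact groups were classified by Andersen-Grodal-M{\o}ller-Viruel \cite{AGMV} for $p$ odd, and by Andersen-Grodal \cite{AG} and M{\o}ller \cite{Mo} for $p=2$, where $\DI(4)$ is the only exotic simple example. The finite half is the theory of saturated fusion systems, or $p$-local finite groups \cite{BLO}, and here no classification is known. At the prime $2$ the only known exotic simple examples are the systems $\Sol(q)$, met by Solomon \cite{So}, related to $\DI(4)$ by Benson \cite{Be}, and constructed by Levi-Oliver \cite{LO} and Aschbacher-Chermak \cite{AC}. Solomon has conjectured that there are no others (see \cite[\S1]{HL}). The goal of this paper is to carry the theory of roots over to the finite half, and with it to classify the simple $2$-fusion systems which possess a large torus.

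We first recall what is needed to state the theorem, and refer to \cite{AKO} for details. A {\em fusion system} $\cF$ over a finite $2$-group $S$ is a category whose objects are the subgroups of $S$ and whose morphisms are injective homomorphisms. It is {\em saturated} if it satisfies two axioms which hold when $S$ is a Sylow subgroup of a finite group and the morphisms are conjugations in that group. It is {\em simple} if it has no proper non-trivial normal subsystem, and its {\em components} are its quasisimple subnormal subsystems. A subgroup of $S$ is {\em weakly closed} if it is its own only $\cF$-conjugate.

By a {\em torus} of $\cF$ we mean a weakly closed abelian subgroup $T\le S$, and we call $W=\Aut_\cF(T)$ its {\em Weyl group}. The basic examples are the $2$-parts of suitable maximal tori in groups of Lie type over $\F_q$, $q$ odd, and in $\Sol(q)$. Their exponent grows with the $2$-part of $q^2-1$. Our main theorem says that a large torus forces a simple system to be one of these.

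\begin{thm}\label{main}
Let $\cF$ be a simple saturated fusion system over a finite $2$-group. If $\cF$ has a weakly closed abelian subgroup of exponent greater than $2^{10}$, then $\cF$ is either the $2$-fusion system of a finite simple group of Lie type over a field of odd order, or a Benson-Solomon system $\Sol(q)$.
\end{thm}

The torus need not be homocyclic or self-centralizing, and the bound does not depend on its rank or on that of $S$. The theorem can be viewed as a finite version of the maximal torus conjecture \cite[Thm.~1.10]{AGMV}, \cite{AG}, which characterizes compact Lie groups among finite loop spaces by the presence of a torus. It is a special case of the following statement, in which $T^m$ is the subgroup of $m$th powers.

\begin{thm}\label{general}
Let $T$ be a torus of a saturated $2$-fusion system $\cF$. Then either $T^{1024}$ is normal in $\cF$, or $\cF$ has a component which is a Benson-Solomon system or the fusion system of a quasisimple group of Lie type over a field of odd order.
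\end{thm}

Earlier work on Solomon's conjecture is mainly of two kinds. In the first, $S$ is small: Oliver \cite{O16} treats sectional rank at most four, and computer searches cover the orders up to $2^9$ \cite{AOV} and recently $2^{10}$ \cite{ten}. The second is Aschbacher's program for systems of component type \cite{A19}, which starts from a given component in the centralizer of an involution. The closest result to ours is his version of Walter's theorem \cite{AW} (see also Henke-Lynd \cite{HL}). It has the same conclusion as Theorem~\ref{main}, but assumes that some involution centralizer has a large component of Lie type and that all components of all involution centralizers are known. We have to produce the components, and have no inductive knowledge of the others. We do not use \cite{AW}, but we rely on Aschbacher's classification of quaternion fusion packets \cite{QFP} to name the groups of Lie type once their long root subgroups have been found.

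The main ingredient is a notion of root. Call a subgroup of $S$ {\em toral} if it is $\cF$-conjugate to a subgroup of $T$. Suppose that $B\le T$ and $x\in S\smallsetminus T$ satisfy the following conditions:
\begin{quote}
$\gen{B,x}$ is toral, $x^2\in B$, the group $T/B$ is cyclic of order at least $8$, and $x$ inverts $(T/B)^2$.
\end{quote}
Let $s\in W$ be conjugation by $x$. A {\em root} is a $W$-conjugate of such a pair $(B,s)$; we call $B$ its {\em wall} and $s$ its {\em reflection}.

\begin{thm}[Root Theorem]\label{root}
Let $T$ be a torus of a saturated $2$-fusion system $\cF$. A $W$-invariant subgroup of $T^4$ which is contained in every wall is normal in $\cF$.
\end{thm}

This takes the place of the formula of Dwyer-Wilkerson \cite[Thm.~7.5]{DW} for the center of a connected $p$-compact group as an intersection of singular sets.

Weak closure can often be seen from $S$ alone. The next consequence covers the finite approximations to maximal torus $2$-normalizers in connected $2$-compact groups, and all wreath products $\Z/2^k\wr P$ with $k>10$.

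\begin{thm}\label{sylow}
Let $P$ be a finite $2$-group acting faithfully on a non-zero $\Z_2$-lattice $\Lambda$, and let $S$ be any extension of $P$ by the module $\Lambda/2^k\Lambda$, where $k>10$. Then every simple saturated fusion system over $S$ is one of those in Theorem~\ref{main}.
\end{thm}

In terms of the classifying space $B\cF$ \cite{BLO,Ch}, the classification says that a simple $2$-local finite group with a large torus is a finite form of a $2$-compact group.

\begin{thm}\label{space}
For $\cF$ as in Theorem~\ref{main} there are a simply connected simple $2$-compact group $X$, a self-equivalence $\sigma$ of $BX$, a finite abelian $2$-group $Z$, and a fibration sequence $BZ\to BX^{h\sigma}\to B\cF$.
\end{thm}

\subsection*{The bound on the exponent and the conjectural picture}
Some bound is needed. The sporadic group $Co_3$ has the same Sylow $2$-subgroup as $\Sol(3)$, and this contains a unique copy of $(\Z/4)^3$ \cite[Lem.~4.9]{AC}. We do not expect $2^{10}$ to be optimal, and Theorem~\ref{root} suggests the following.

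\begin{conj}
Theorem~\ref{main} holds for tori of exponent greater than $4$.
\end{conj}

At odd primes there are many further exotic systems with large tori; see Craven-Oliver-Semeraro \cite{COS}.

\subsection*{Organization of the paper}
Section~\ref{skeleton} proves Theorems~\ref{main} and \ref{general}, referring forward for the key statements. Section~\ref{roots} proves the Root Theorem. Section~\ref{product} gives a criterion for a product of simple subsystems to be normal, and Section~\ref{rankone} applies it to root systems of rank one. Section~\ref{systems} determines how roots can lie relative to each other. Sections~\ref{classical} and \ref{sol} construct the components of Lie type and of Benson-Solomon type. Section~\ref{consequences} proves Theorems~\ref{sylow} and \ref{space}. The results quoted from the literature are stated in the appendix, Section~\ref{app}.

\subsection*{Notation}
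Throughout, $\cF$ is a saturated fusion system over a finite $2$-group $S$, with torus $T$ and Weyl group $W$. `Conjugate' and `morphism' refer to $\cF$ unless we say otherwise. For $A$ abelian, $\Omega_k(A)$ is the subgroup of elements of order dividing $2^k$. We say that an element or subgroup lies in a subsystem if it lies in its Sylow subgroup. For $Z\le T$ fully centralized we put $\cF_Z=C_\cF(Z)/Z$. We use two consequences of saturation without comment: an isomorphism from an abelian subgroup $P$ onto a fully centralized subgroup extends over $C_S(P)$, and some morphism defined on $N_S(P)$ takes $P$ to a fully normalized subgroup.

\section{Skeleton of the proof of the main Theorems~\ref{main} and \ref{general}}\label{skeleton}

As in \cite{AGMV}, we study $\cF$ through the centralizers of its toral subgroups. The plan is to start with any root and pass to longer and longer ones. If the process stops we have found a long root subgroup. If it does not stop after two steps we have found the root system of $\DI(4)$.

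Let $\alpha=(B,s)$ be a root. Its {\em line} $\ell=[T,s]$ is cyclic (Lemma~\ref{basic}) and plays the role of the coroot. The order of $\ell$ is the {\em size} of $\alpha$, and the involution in $\ell$ is its {\em center}. We call $\alpha$ {\em quaternionic} if its center lies in $B$, and {\em dihedral} otherwise; the models are $\SU(2)$ and $\SO(3)$. A dihedral root is {\em doubled} if $\Omega_2(\ell)$ lies in the line of a quaternionic root, as happens in $\SU_3(q)$.

A {\em big} root is a quaternionic root of size at least $2^8$. For $\alpha$ big we put $A_\alpha=\Omega_4(\ell)$, and say that $\alpha$ {\em belongs to} $A_\alpha$. For an involution $z\in T$ let
\[
\cA(z)=\{A_\alpha \mid \alpha \text{ is a big root with center } z\}.
\]
A member of $\cA(z)$ is {\em classical} if it is normalized by the reflection of every root whose wall contains $z$.

\begin{proof}[Proof of Theorems~\ref{main} and \ref{general} using Sections~\ref{roots}--\ref{sol}]
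Suppose that $T^{1024}$ is not normal. By the Root Theorem some wall does not contain it, so there is a root of size at least $2^{10}$.

Suppose first that this root is dihedral. If it is doubled, the quaternionic root in question has a wall meeting its line in a group of order two, and so has size at least $2^9$. If it is not doubled, apply Proposition~\ref{frame} to its $W$-orbit. Either case (c) of that proposition occurs, and gives a quaternionic root of size at least $2^{10}$, or the Rank One Theorem~\ref{one} applies, and gives a component of type $\PSL_2(q)$.

We can hence assume that there is a quaternionic root $\alpha$ of size at least $2^9$, with center $z$. If $A_\alpha$ is classical, Proposition~\ref{lie} gives a component of Lie type. Otherwise $A_\alpha$ is moved by the reflection of a root $\beta$ whose wall contains $z$, and $\beta$ is big by Corollary~\ref{frames}. If $A_\beta$ is classical we again use Proposition~\ref{lie}. If not, Proposition~\ref{exc} applies, and Proposition~\ref{solprop} gives a Benson-Solomon component. This proves Theorem~\ref{general}.

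In the situation of Theorem~\ref{main} the group $T^{1024}$ is non-trivial, hence not normal, and the component just found must be $\cF$ itself.
\end{proof}

\section{Tori and roots}\label{roots}

\begin{lemma}\label{toral}
\begin{enumerate}
\item A toral subgroup lies in $T$ if it is fully centralized, or if it is normalized by $T$.
\item Every morphism between subgroups of $T$ is the restriction of an element of $W$.
\item Let $Z\le T$ be fully centralized. Then $T$ is a torus of $C_\cF(Z)$ with Weyl group $C_W(Z)$, and $T/Z$ is a torus of $\cF_Z$. For $Z\le P\le C_S(Z)$, the group $P$ is toral in $\cF$ if and only if it is toral in $C_\cF(Z)$, if and only if $P/Z$ is toral in $\cF_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
An isomorphism from a subgroup of $T$ onto a fully centralized subgroup extends over $T$, and the extension maps $T$ to itself. This gives the first claim of (1), and (2). If $T$ normalizes the toral group $P$, a morphism on $N_S(P)$ which takes $P$ into $T$ preserves $T$, so $P\le T$. For (3), note that by (2) a morphism $P\to T$ can be adjusted to be the identity on $Z$.
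\end{proof}

\begin{lemma}\label{basic}
Let $(B,s)$ be a root with line $\ell$.
\begin{enumerate}
\item The group $\ell$ is cyclic, is inverted by $s$, and maps onto $(T/B)^2$. Moreover $|C_T(s):B|\le2$. A quaternionic root has size $|T/B|$ and $C_T(s)=B$. A dihedral root has size $|T/B|/2$, and its reflection centralizes $\Omega_1(T)$.
\item Let $t\in T$ represent the involution of $T/B$. After conjugating the root and $t$ by an element of $W$, the reflection is induced by a conjugate of $t$ in $S\smallsetminus T$.
\item For $Z\le T$ fully centralized, the roots of $C_\cF(Z)$ are the roots of $\cF$ whose wall contains $Z$, and the roots of $\cF_Z$ are their images.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s^2=1$, and $s$ acts on $T/B\cong\Z/m$ as $-1$ or $-1+m/2$. Since $\ell\cong T/C_T(s)$, and $\ell\cap B$ is both inverted and centralized, (1) follows. For (2), take $x$ as in the definition. A morphism $\gen{B,x}\to T$ which is the identity on $B$ sends $x$ to $tb$ with $b\in B$, and we replace $x$ by $xb^{-1}$.

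For (3), suppose $Z\le B$ and that $w(B,s)$ is realized by $x$. Extend $w^{-1}\colon w(Z)\to Z$ over $C_S(w(Z))$, which contains $T$ and $x$. The image of $x$ realizes a $C_W(Z)$-conjugate of $(B,s)$. Conversely let $x$ realize a root $(B,s)$ of $C_\cF(Z)$. A morphism which is the identity on $BZ$ sends $x$ to an element of $T$ with square in $B$. If $Z\not\le B$ this element lies in $BZ$, and so does $x$, which is absurd. The rest is Lemma~\ref{toral}(3).
\end{proof}

\begin{lemma}\label{fix}
An automorphism $g$ of $2$-power order of a finite abelian $2$-group $A$ with $C_A(g)=C_A(g^2)$ is trivial.
\end{lemma}

\begin{proof}
Otherwise choose $a\notin C_A(g)$ such that $a^2$ and $[a,g]$ lie in $C_A(g)$. Then $[a,g]^2=[a^2,g]=1$, so $g^2$ fixes $a$.
\end{proof}

The proof of the Root Theorem starts from a maximal toral subgroup sticking out of $T$, a device which goes back to Goldschmidt \cite{Go} and is used for fusion systems by Oliver \cite{O22}. As in \cite[\S3]{AGMV}, everything then comes down to a non-toral subgroup of rank two.

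\begin{proof}[Proof of Theorem~\ref{root}]
Let $T'\le T^4$ be $W$-invariant and not normal. By \ref{r-normal} it is not strongly closed, so there is $x\notin T'$ which is conjugate into $T'$ and has $x^2\in T'$. By Lemma~\ref{toral}(2), $x\notin T$. Consider all pairs $(B,x)$ such that $B\le T$, the element $x\in S\smallsetminus T$ is conjugate into $T'$, $x^2\in B$, and $\gen{B,x}$ is toral. Choose one with $|B|$ maximal and $B$ fully centralized.

Replace $\cF$, $T$, $T'$ by $\cF_B$, $T/B$, $T'B/B$. The set $Y$ of involutions outside $T$ which are conjugate into $T'$ is then non-empty, so $T'\ne1$, and maximality gives
\begin{equation}\label{dagger}
\gen{y,u}\text{ is not toral, for any } y\in Y \text{ and } 1\neq u\in T.
\end{equation}
It is enough to show that now $T$ is cyclic and that some element of $Y$ inverts $T^2$, for then $B$ is a wall which does not contain the original $T'$.

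Among commuting pairs $(t,x)$, with $t\in T'$ an involution and $x\in Y$, choose one for which $C=C_S(\gen{t,x})$ has maximal order. Such pairs exist, as $T'$ meets $Z(S)$. Take $\varphi\colon C_S(x)\to S$ with $\varphi(x)\in T'$. By \eqref{dagger}, $(\varphi(x),\varphi(t))$ is again such a pair, so $\varphi$ maps $C$ onto its centralizer. Put
\[
U=C_T(x),\qquad Q=\varphi^{-1}\bigl(C_T(\varphi(t))\bigr).
\]
These are normal subgroups of $C$. The group $Q$ is toral and contains $x$, so $Q\cap T=1$, and hence $[Q,U]=1$. The situation is symmetric in the two pairs, with $\varphi$ exchanging the roles of $U$ and $Q$.

{\em Step 1: $x$ inverts an element of order $4$ in $T$.} If $x=g^2$ with $g\in Q$, then $C_T(g)=C_T(g^2)$. So $g$ centralizes $T$ by Lemma~\ref{fix}, and $g\in T$, which is false. By symmetry $t$ is not a square in $U$. Since $t\in T^4$, the element $x$ does not centralize $T^2$. Thus $[T,x]$ has exponent at least $4$.

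{\em Step 2: If $a\in T$ has order $4$ and is inverted by $x$, then $C_Q(a)=1$.} Suppose $1\ne g\in Q$ centralizes $a$. Then $\gen{g,xa^2}=\gen{g,x}^a$ is a toral subgroup of $C$. As $1\ne\varphi(g)\in T$, we get $\varphi(xa^2)\in T$ from \eqref{dagger}. Hence $a^2\in Q\cap T=1$, a contradiction.

{\em Step 3: $Q$ and $U$ are elementary abelian.} Take $a$ as in Step 1, and $g\in Q$. As $a^2\in U$, the commutator $[a,g]$ has square $1$. It is inverted by $x$, so it lies in $U$ and commutes with $g$. Thus $g^2$ centralizes $a$, and $g^2=1$. The claim for $U$ follows by symmetry. For $b\in T$ we have $bb^x\in U$, so $x$ inverts $T^2$.

{\em Step 4: $T$ is cyclic.} Suppose that $Q$ contains a four-group $\gen{g,h}$, and let $b\in T$. Since $bb^x\in U$ has square $1$ and commutes with $Q$, the elements $bb^g$, $bb^h$, $b^gb^h$ are inverted by $x$. They are centralized by $g$, $h$, $gh$ respectively, so they have square $1$ by Step 2. But
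\[
b^2=(bb^g)(bb^h)(b^gb^h)^{-1},
\]
so $T^4=1$, a contradiction. Hence $|Q|=2$, and by symmetry $U=\gen t$. The involutions of $[T,x]$ lie in $U$, so $T/U\cong[T,x]$ is cyclic. As $U\le T^2$, so is $T$.
\end{proof}

\begin{lemma}[Rigidity Lemma]\label{rigid}
Let $P$ be a toral subgroup of exponent at least $4$. Suppose that every conjugate of $P$ which meets $T$ non-trivially lies in $T$. Then every conjugate of $P$ lies in $T$.
\end{lemma}

\begin{proof}
Otherwise we can assume $P\cap T=1$. Choose $B\le T$ maximal such that $\gen{B,P}$ is toral, and $g\in P$ of order $4$. Put $R=B\gen{g^2}$, and take $\theta\colon N_S(R)\to S$ with $\theta(R)\le T$. By hypothesis $\theta(P)\le T$. So $N=\theta^{-1}(T)$ is a toral normal subgroup of $N_S(R)$ containing $BP$, and $N\cap T=B$. If $a\in T$ is fixed by $g^2$ modulo $B$, it normalizes $R$, so $[a,g]\in N\cap T=B$. By Lemma~\ref{fix}, $g$ acts trivially on $T/B$. Then $T$ normalizes $R$, so $g^2\in T$, a contradiction.
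\end{proof}

\section{A criterion for normality}\label{product}

The following criterion will be applied both to $\PSL_2(q)$ and to $\Sol(q)$. It is in the spirit of Aschbacher's results on tight embedding \cite{A76,A19}.

\begin{prop}[Product Criterion]\label{prod}
Let $\cL=\cL_1\times\dots\times\cL_n$ be a subsystem of $\cF$ over $D=D_1\times\dots\times D_n$, where each $\cL_i$ is saturated and simple with one class of involutions. Suppose that $Z(D_i)=\gen{z_i}$ has order two, that $z_i\in T^4$, and that $z_i$ is a square in $D_i$. Put $z_I=\prod_{i\in I}z_i$ and $z=z_1\cdots z_n$. Assume the following.
\begin{enumerate}
\item[(a)] The set $X$ of involutions in $\bigcup D_i$ is closed under conjugacy.
\item[(b)] A wall which contains $z_I$ contains $z_i$ for all $i\in I$.
\item[(c)] Both $S$ and $\Aut_\cF(D)$ permute the $\cL_i$. Every $C_\cF(z)$-morphism defined on a subgroup of $D$ is an $\cL$-morphism followed by an element of $\Aut_\cF(D)$.
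\end{enumerate}
Then $\cL$ is normal in $\cF$, and $\bigcap_iN_S(D_i)$ is strongly closed.
\end{prop}

\begin{proof}
Put $Z_I=\gen{z_i\mid i\in I}$ and $Z=Z(D)$, so that $\bigcap_i N_S(D_i)=C_S(Z)$. Distinct commuting elements of $X$ lie in the same factor exactly when their product is in $X$, so morphisms preserve this relation. In particular an element of $W$ taking $z_I$ to $z_J$ takes $Z_I$ to $Z_J$.

A fully centralized conjugate $y$ of $z_I$ is a $W$-conjugate, so it lies in $D$. If $J$ is its support, then $y$ is $\cL$-conjugate to $z_J$ and $C_S(y)\le C_S(z_J)$. Thus $z_I$ is conjugate to a fully centralized $z_J$. By (b) and the Root Theorem, $Z_J$ is normal in $C_\cF(z_J)$. Moving source and target to $z_J$, we obtain:
\begin{itemize}
\item[($*$)] If $g\in C_S(z_I)$ and $\chi$ is a morphism on $\gen{z_I,g}$ with $\chi(z_I)=z_K$, then $g$ centralizes $Z_I$ if and only if $\chi(g)$ centralizes $Z_K$.
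\end{itemize}

{\em Step 1: A conjugate $y$ of $z_I$ which centralizes $Z$ lies in $D$.} Take $\varphi\colon C_S(y)\to S$ with $\varphi(y)=z_J$. There is one $\varphi(z_i)$ in each factor, so some $\cL$-morphism $\psi$ on $C_D(\varphi(Z))$ takes $\varphi(z)$ to $z$. Then $\psi\varphi$ is a $C_\cF(z)$-morphism $Z\gen y\to D$, and (c), applied to its inverse, gives $y\in D$. If $z_I=z$ we can take $z_J=z$, and (c) shows that $y$ is $\cL$-conjugate to $z$.

{\em Step 2: Every conjugate of every $z_I$ centralizes $Z$.} If not, choose such a conjugate $y$ moving the largest possible number $2m$ of factors. As each $z_i$ is a square, $C_D(y)$ contains a diagonal subgroup $\Delta\cong(\Z/4)^m$ whose involutions are elements $z_I$, with $y$ moving each $i\in I$. Take $\varphi\colon C_S(y)\to S$ with $\varphi(y)=z_J$.

We claim that $\varphi(\Delta)$ acts faithfully on the factors. Otherwise some $z_I\in\Delta$ has $\varphi(z_I)\in D$, by Step 1. Compose $\varphi$ with an $\cL$-morphism on $C_D(\varphi(z_I))$ which takes $\varphi(z_I)$ to some $z_K$. The composite takes $y$ into $D$, so $y$ centralizes $Z_I$ by ($*$). This is false.

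An orbit of $\varphi(\Delta)$ on which $\varphi(\Delta^2)$ acts through a group of rank $k\geq1$ has at least $4^k\ge4k$ points. These ranks add up to at least $m$, so such orbits contain at least $4m$ points in all. Each of these points is moved by at least half of $\varphi(\Delta^2)$. Since the identity moves nothing, some element of $\varphi(\Delta^2)$ moves more than $2m$ factors, contrary to the choice of $y$.

{\em Step 3: Conclusion.} Let $\varphi\colon P\to S$ be a morphism with $z\in P$, and $y=\varphi(z)$. By Steps 1 and 2 there is an $\cL$-morphism $\psi$ on $C_D(y)$ with $\psi(y)=z$. On $\varphi^{-1}(D)$ the composite $\psi\varphi$ fixes $z$, so $\varphi^{-1}(D)\le D$ by (c). This applies also to a morphism $\theta\colon C_S(y)\to S$ with $\theta(y)=z$. As $\theta\varphi(P\cap D)\le D$ by (c), we get $\varphi(P\cap D)\le D$. On $P\cap D$ we have $\varphi=\psi^{-1}\circ(\psi\varphi)$, which is an $\cL$-morphism followed by an element of $\Aut_\cF(D)$.

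By Alperin's fusion theorem such morphisms $\varphi$ generate $\cF$. So $\cL$ is weakly normal, and hence normal by \ref{r-normal}. Finally $\theta$ takes the coordinates of $y$ to the $z_i$. Hence $\varphi(g)$ centralizes $Z$ if and only if $\theta\varphi(g)$ does, and by ($*$) if and only if $g$ does.
\end{proof}

\section{Root systems of rank one}\label{rankone}

\begin{thm}[Rank One Theorem]\label{one}
Let $A_1,\dots,A_n$ be the $W$-conjugates of a cyclic subgroup of order $8$ in $T$. Write $A_i^2=\gen{v_i}$ and $t_i=v_i^2$. Assume that $v_i\in T^4$, that some wall omits $t_1$, and that every wall either contains all the $v_j$, or omits one $t_i$ and contains $v_j$ for all $j\neq i$.

Then $\cF$ has a normal subsystem $\cL_1\times\dots\times\cL_n$, where $\cL_i$ is the fusion system of a group $\PSL_2(q)$, $q$ odd, over a dihedral group $D_i$ containing $v_i$. The conjugates of $t_1$ are the involutions in $\bigcup D_i$, the line of a root whose wall omits $t_i$ lies in $D_i$, and $\bigcap_iN_S(D_i)$ is strongly closed.
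\end{thm}

\begin{proof}
The walls show that the $t_i$ form a basis of an elementary abelian group $Z$. Let $X$ be the conjugacy class of $t_1$. If $Z'\le Z$ is fully centralized with support $I$, every wall containing $Z'$ contains $v_i$ for $i\in I$. So the Root Theorem gives
\begin{equation}\label{support}
\gen{v_i\mid i\in I}\text{ is normal in }C_\cF(Z').
\end{equation}

{\em Step 1: The conjugates of $v_1$ are the $v_i^{\pm1}$.} Let $g$ be a conjugate with $g^2\in T$, and take $\theta\colon C_S(g^2)\to S$ with $\theta(g^2)=t_i$ fully centralized. Then $\theta(g)$ is $C_\cF(t_i)$-conjugate to $v_i$, so it lies in $T$ by \eqref{support}. As $\theta(T)=T$, also $g\in T$. Now use the Rigidity Lemma.

{\em Step 2: Each $x\in X\smallsetminus T$ inverts one $v_i$ and centralizes the others.} Take $\varphi\colon C_S(x)\to S$ with $\varphi(x)=t_k$. If $x$ centralized all $v_i$, Step 1 would give $\varphi(Z)=Z$ and $x\in Z$. So it does not.

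Let $Z'$ consist of those $u\in C_Z(x)$ for which $\varphi(u)$ centralizes $v_k$. It has index at most two in $C_Z(x)$. If $x$ interchanges $t_i$ and $t_j$, it contains $t_it_j=(v_iv_i^x)^2$. A morphism on $C_S(\varphi(Z'))$ taking $\varphi(Z')$ into $T$ takes $v_k$ into $T$, so $\gen{Z',x}$ is toral. After applying a morphism defined on $C_S(Z')$ we can assume $Z'$ fully centralized. Then $x$ is toral in $C_\cF(Z')$, so by \eqref{support} it centralizes $v_i$ for $i$ in the support of $Z'$. Hence $x$ interchanges no two $t_i$. So $|Z:Z'|\le2$, and the support omits at most one index.

Let $X_i$ consist of $t_i$ and the elements of $X$ inverting $v_i$. If $x$ is one of the latter, then $x\gen{v_i}=x[x,A_i]\subseteq X_i$.

{\em Step 3: Distinct commuting elements of $X_i\smallsetminus T$ have product $t_i$, and $[X_i,X_j]=1$ for $i\neq j$.} First, if $x\in X_i$ and $y\in X_j$ commute and $i\ne j$, then $xy\notin X$. For if neither lies in $T$, then $xy$ inverts both $v_i$ and $v_j$. If $x=t_i$, a morphism on $C_S(y)$ taking $y$ into $T$ takes $v_i$ into $T$, and so takes $xy$ to some $t_kt_l$, which is not in $X$.

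Now let $x,y\in X_i\smallsetminus T$ be distinct and commute, and take $\varphi$ as in Step 2. As $xt_i,yt_i\in X$, the first remark gives $\varphi(t_i)\in X_k$ and then $\varphi(y)\in X_k$. So $\varphi(xy)\in X$. Thus $xy\in X$, and it centralizes every $v_j$. It is therefore some $t_j$, and $j=i$ by the first remark.

If $x\in X_i$ and $y\in X_j$ do not commute, let $c$ be the central involution of the dihedral group $\gen{x,y}$. This group normalizes $X_i$ and conjugates $x$ to $xc$, so $c=t_i$. Likewise $c=t_j$, and $i=j$.

{\em Step 4: $D_i=\gen{X_i}$ is dihedral, with set of involutions $X_i$.} Put $X'=X_i\smallsetminus T$. Call a cyclic group $C$ {\em good} if each $x\in X'$ inverts $C$ and has $xC\subseteq X'$, and $C$ contains every product $xy$, with $x,y\in X'$, of order at most $|C|$. The group $\gen{v_i}$ is good. Indeed, if $c=xy$ has order $4$, then $c^2=t_i$ and $c$ centralizes $v_i$. So $(xv_i)y=v_i^{-1}c$ has square $1$, and lies in $\gen{t_i}$ by Step 3.

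Let $C$ be good of order at least $4$, and suppose that $X'$ is not a single coset of $C$. Then some product $x_0y_0$ has order $2|C|$. The square of any such product generates $C$. We claim that for fixed $x$ all $y\in X'$ with $|xy|=2|C|$ lie in one coset of $C$. Suppose $y,y'$ do not. Modulo $C$ they commute with $x$, and after replacing $y'$ by a conjugate of $y$ in $\gen{y,y'}$ we can assume that they commute with each other. Then $c=xy$, $c'=xy'$ and $c^{-1}c'=yy'$ lie outside $C$ and have squares in $C$, so these squares generate $C$. But $c$ and $c'$ centralize $C$ and their commutator has order at most two, so $(c^{-1}c')^2\in C^2$. This proves the claim.

So each $x$ determines at most one group $\gen{xy}$ of order $2|C|$. If $x\in x_0C$, it determines $\gen{x_0y_0}$. Otherwise $xx_0$ has order at least $2|C|$, and in the dihedral group $\gen{x,x_0}$ we see that $x$ and $x_0$ determine the same group. Hence $\gen{x_0y_0}$ is good. Continuing, we reach a cyclic group $C_i$ with $X'=xC_i$, as wanted.

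The $D_i$ generate their direct product $D$. Every morphism defined on $D$ permutes the $X_i$, and so the $D_i$ and the $C_i$. Moving each $t_i$ to a fully centralized conjugate shows that all $D_i$ have the same order.

{\em Step 5: $D$ is normal in $\cN=C_\cF(t_1\cdots t_n)$.} Put $V_j=\prod_i\Omega_j(C_i)$. By \ref{r-normal} it suffices to show that the terms of the central series $V_1\le V_2\le\dots\le\prod C_i\le D$ are strongly closed in $\cN$. For $V_1$ and $V_2$ this is \eqref{support}. Let $V=V_j$, $j\ge2$, be strongly closed, hence normal, and let $V'$ be the next term. Let $y$ be $\cN$-conjugate to $b\in V'$.

We claim that $y$ centralizes $D/V$. Since $b$ normalizes each $\gen{v_i}$ and $V$ is normal, so does $y$, and $y$ normalizes each $D_i$. This settles the case $V'=D$. Otherwise $y$ centralizes $V$ and $y^2\in V$. Let $y$ act on $C_i$ with exponent $\lambda\equiv1\pmod 4$, and write $x^y=xc$ for $x\in D_i\smallsetminus C_i$. Then $xc^{1+\lambda}=x^{y^2}\in x\,\Omega_{j-1}(C_i)$, so $c\in V$, which proves the claim.

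In $\cN/V$, move the images of $y$ and $b$ to the same fully centralized element, by morphisms defined on their centralizers. These lift to morphisms $\varphi$ on $D\gen y$ and $\psi$ on $D$ with $\varphi(y)\in\psi(b)V$. Both map $V'$ onto itself, so $y\in V'$.

{\em Step 6: Conclusion.} The fusion system $\cL_i$ of $\PSL_2(q)$ over $D_i$ is generated by the inner automorphisms and all automorphisms of the four-groups $U=\gen{x,t_i}$. Put $P=U\times\prod_{j\ne i}D_j$, and take $\varphi\colon C_S(x)\to S$ with $\varphi(x)=t_k$. By Steps 1 and 3, $\varphi(U)\le D_k$ and $\varphi(P)=\varphi(U)\times\prod_{j\ne k}D_j$. Conjugation by $v_k$, pulled back along $\varphi$, and conjugation by $v_i$ together generate $\Aut(U)\times1\le\Aut(P)$. So $\prod\cL_i$ is contained in $\cF$, and the Product Criterion applies. The statement about lines follows from Lemma~\ref{basic}(2), since $T$ normalizes each $D_i$ and $W$ permutes the groups $D_i\cap T$.
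\end{proof}

\section{The relative position of roots}\label{systems}

The Weyl group need not lift to a reflection group over $\Z_2$, so the classification of such groups is not available. We use the Rank One Theorem instead.

\subsection{Dihedral roots}

\begin{lemma}[Separation Lemma]\label{sep}
Let $(B,s)$ be a dihedral root of size at least $2^6$ which is not doubled. Then every element of $W$ which centralizes $R=\Omega_4(T)$ normalizes its line $\ell$.
\end{lemma}

\begin{proof}
We have $R=B_0\times\Omega_4(\ell)$, where $B_0=B\cap R$. Let $(B',s')$ be a root with line $\ell'$ and $B'\ge B_0$. If $|B'\cap\ell|\le4$ then $|T/B'|\ge16$, so the image of $\Omega_4(\ell')$ in $R/(R\cap B')$ has order at least $8$. In particular $|B'\cap\ell|\neq4$.

If $|B'\cap\ell|=2$ for some such root, put $B_1=B_0\Omega_1(\ell)$; otherwise put $B_1=B_0$. We can assume that $B_1$ is fully centralized. In both cases the Rank One Theorem applies, with $n=1$, to $\Omega_3(R/B_1)$ in $\cF_{B_1}$. By \ref{r-comp} the resulting subsystem is the image of a normal component of $C_\cF(B_1)$, whose Sylow subgroup $K$ is dihedral or quaternion. The group $C=K\cap T$ is invariant under $C_W(B_1)$. By Lemma~\ref{basic}(2), a root with $B'\cap R=B_1$ is $C_W(B_1)$-conjugate to one realized by an element of $KB_1$. So its line lies in $C$, and $C$ is cyclic.

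If $B_1=B_0$, then $\ell\le C$ and we are done. Otherwise take a root with $B'\cap R=B_1$. The group $\Omega_4(\ell')$ has order $16$ and maps onto $R/B_1$. So this root is quaternionic, and $\Omega_4(\ell')$ maps isomorphically onto $R/B_0$. Now $s$ centralizes $B_1$, so it normalizes $\Omega_4(\ell')\le C$, and it inverts $R/B_0$. Thus $\Omega_3(\ell')=[\Omega_4(\ell'),s]\le\ell$, and $(B,s)$ is doubled.
\end{proof}

\begin{lemma}\label{two}
Let $(B,s)$ and $(B',s')$ be dihedral roots with lines $\ell$ and $\ell'$. Assume that the first has size at least $2^7$ and is not doubled. If the two have the same center, then $\Omega_3(\ell)=\Omega_3(\ell')$. Otherwise $\Omega_3(\ell)\le B'$.
\end{lemma}

\begin{proof}
Write $T$ additively, and put $e=1-s$, $e'=1-s'$ and $\rho=ss'$. Both $e$ and $e'$ kill $\Omega_1(T)$. Hence $ee'$ kills $\Omega_2(T)$, and $\rho^8$ centralizes $\Omega_4(T)$. By the Separation Lemma, $\rho^8$ normalizes $\ell$.

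On $\ell$ we have $\rho+\rho^{-1}=ee'-2$, which is multiplication by an integer $\tau_1\equiv2\pmod4$. So for $k=1,2,4$ the operator $\rho^k+\rho^{-k}$ acts on $\ell$ by an integer $\tau_k\equiv2\pmod 4$, where $\tau_{2k}=\tau_k^2-2$. For $a\in\ell$ we have $\rho^{2k}a=\tau_k\rho^ka-a$, and therefore
\[
0\equiv\rho^8a\equiv\tau_4\tau_2\tau_1\,\rho a\equiv-\tau_4\tau_2\tau_1\,e'a\pmod\ell .
\]
Thus $8e'\ell\le\ell\cap\ell'$. If the centers agree, $e'\ell$ has order $|\ell|/2$, so $|\ell\cap\ell'|\ge8$. If they differ, $s'$ centralizes $8\ell$, so $16\ell\le B'$.
\end{proof}

\begin{prop}\label{frame}
Let $\Phi$ be a $W$-invariant set of dihedral roots of size at least $2^7$, none of them doubled. Let $A_1,\dots,A_n$ be the subgroups of order $8$ in their lines, with $v_i$, $t_i$ as in Theorem~\ref{one}. Then the $A_i$ generate their direct product, and a root in $\Phi$ whose line contains $A_i$ has all the other $A_j$ in its wall. Every root $(B,s)$ satisfies one of the following.
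\begin{enumerate}
\item[(a)] $B$ contains every $v_j$.
\item[(b)] $s$ inverts one $v_i$, and $B$ omits $t_i$ and contains the other $v_j$.
\item[(c)] $s$ interchanges two groups $A_i$ and $A_k$, and $B$ contains the other $v_j$. The root is quaternionic, of size at least that of any root in $\Phi$ whose line contains $A_i$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertions follow from Lemma~\ref{two}. The reflection $s$ permutes the $A_j$ and has cyclic commutator on their product. So it centralizes all of them, except possibly for one which it normalizes or two which it interchanges. If it centralizes $A_j$, then $v_j\in B$.

Suppose $s$ acts non-trivially on $A_i$ and normalizes it, so that the center of the root is $t_i$. If $s$ centralizes $v_i$, then $t_i\in B$, the root is quaternionic, and $v_i\in C_T(s)=B$. If $s$ inverts $v_i$, its line contains $v_i$, and $t_i\notin B$ since no root in $\Phi$ is doubled.

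If $s$ interchanges $A_i$ and $A_k$, its center $t_it_k$ is the square of the fixed element $v_is(v_i)$, so it lies in $B$. As $t_i\notin B$, a line containing $A_i$ embeds in $T/B$.
\end{proof}

\subsection{Quaternionic roots}

\begin{cor}\label{frames}
Let $z\in T$ be an involution and $\cA(z)=\{A_1,\dots,A_n\}$. Write $A_i=\gen{a_i}$ and $v_i=a_i^4$. The groups $A_i/\gen z$ generate their direct product, and a big root belonging to $A_i$ has all the other $A_j$ in its wall. Every root $(B,s)$ with $z\in B$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $B$ contains every $A_j^2$.
\item[(b)] $B$ omits one $v_i$ and contains the other $A_j^2$. The root has center $z$.
\item[(c)] $s$ interchanges two groups $A_i$ and $A_k$, and $B$ contains the other $A_j^2$. The root is quaternionic with center $v_i^{-1}s(v_i)$, of size at least half that of any big root belonging to $A_i$.
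\end{enumerate}
In cases (a) and (b), $s$ normalizes every $A_j$.
\end{cor}

\begin{proof}
We can assume $z$ fully centralized. A big root with center $z$ becomes a dihedral root of $\cF_z$ of size at least $2^7$. It is not doubled, for otherwise some $v_i$ would lie both in the wall and in the line of a root of $\cF$. Now apply Proposition~\ref{frame} to $\cF_z$. In (c) the center is $zv_is(v_i)$, and $v_is(v_i)$ is the square of a fixed element.
\end{proof}

\begin{lemma}\label{unique}
Let $\beta$ be a big root with center $z'$, whose wall contains $z$ and whose reflection interchanges $A_1,A_2\in\cA(z)$. If $\delta$ is a big root with center $z'$ whose wall contains $z$, then $A_\delta=A_\beta$.
\end{lemma}

\begin{proof}
We can assume $z$ fully centralized and $a_2=s_\beta(a_1)$, so $z'=v_1^{-1}v_2$. Let $A_\delta=\gen d$. For $i=1,2$ let $(B_i,s_i)$ be a big root belonging to $A_i$. Since $z'\notin B_i=C_T(s_i)$, we have $s_i(d)=dc$ with $c$ a generator of $A_i$. In $\cF_z$ the roots $\delta$ and $s_i(\delta)$ are big and have the same center, and they belong to different groups because $c^4\notin\gen{d,z}$. Corollary~\ref{frames} for $\cF_z$ gives $dc\in B_\delta$. As $d^4\notin B_\delta$, we get $v_i\notin B_\delta$.

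This holds for both $i$, so $s_\delta(a_1)=a_2^\lambda$ for some odd $\lambda$, and $\lambda\equiv1\pmod4$ as the center is $z'$. The element $(a_1^{-1}a_2^\lambda)^2$ of $A_\delta$ is congruent modulo $\gen z$ to the element $(a_1^{-1}a_2)^2$ of order $4$ in $A_\beta$. So $A_\delta\not\le B_\beta$, and $A_\delta=A_\beta$ by Corollary~\ref{frames}.
\end{proof}

The next proposition finds the $21$ roots of $\DI(4)$, indexed by the flags of the Fano plane.

\begin{prop}\label{exc}
Let $\alpha$ be a quaternionic root of size at least $2^9$ with center $z$. Let $\beta$ be a root whose wall contains $z$ and whose reflection moves $A_\alpha$, and assume that $A_\beta$ is not classical. Then $\cA(z)$ has three members, and $V=\Omega_1(A_1A_2A_3)$ has rank three. Moreover:
\begin{enumerate}
\item The reflections of the big roots with center in $V$ induce $\GL(V)$ on $V$. Those fixing $z$ are transitive on $V\smallsetminus\gen z$, and induce a group of order at least $48$ on $\gen{v_1,v_2,v_3}$.
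\item The wall of a big root with center $p\in V$ meets $V$ in a four-group $U$. The member of $\cA(p)$ to which it belongs depends only on $p$ and $U$; call it $A(p,U)$.
\item A root whose wall does not contain $V$ has its center in $V$.
\item The group $E$ generated by all $A(p,U)^2$ is generated by the six groups $A(p,\gen{z,p})^2$, for $p\in V\smallsetminus\gen z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_1=A_\alpha$ and $a_2=s_\beta(a_1)$. Put $z'=v_1^{-1}v_2$ and $U=\gen{z,z'}$. As $A_\beta$ is not classical, there is a big root $\delta$ with center $z'$ and $A_\delta\ne A_\beta$. By Lemma~\ref{unique} its wall omits $z$. So $s_\delta(z)=zz'=s_\alpha(z')$, and $\gen{s_\alpha,s_\delta}$ induces $\Aut(U)$ on $U$.

Exactly one member of $\cA(z')$ has a big root whose wall contains $U$. So the same holds for $z$ and $zz'$. But a big root belonging to $A_j\in\cA(z)$ has $z'$ in its wall precisely when $j\neq1,2$. Hence $\cA(z)=\{A_1,A_2,A_3\}$, and $A_3$ is $W$-conjugate to $A_\beta$. Thus $A_3$ is not classical, and the reflections of type (c) induce $\Sigma_3$ on $\cA(z)$. In particular every $A_i$ has a root of size at least $2^9$, and all roots of type (c) are big.

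The group $V=\gen{z,v_1v_2,v_2v_3}$ is normalized by $C_W(z)$. The group $N_W(U)$ permutes $A_\beta$, $s_\alpha(A_\beta)$ and $A_3$, whose subgroups of order $8$ are generated by
\begin{equation}\label{three}
a_1^{-1}a_2,\qquad a_1a_2,\qquad a_3^2 .
\end{equation}
The involutions in the group generated by these elements are those of $V$, so $N_W(U)$ normalizes $V$ too. The reflections found so far are transitive on the four-groups of $V$ containing $z$ and on the involutions of $U$. So they induce a subgroup of $\GL(V)$ of order divisible by $42$, which is $\GL(V)$. A big root belonging to $A_i$ inverts $v_i$ and centralizes the other $v_j$. This gives (1), and (2) follows by transitivity.

Every wall contains an involution of $V$, which we can take to be $z$, so (3) follows from Corollary~\ref{frames}. The elements \eqref{three} generate a group containing $A^2$ for all $A\in\cA(z)$, and hence by symmetry for all $A\in\cA(p)$, $1\ne p\in U$. The first two already generate $A_1^2$ and $A_2^2$. Letting $U$ run through the four-groups containing $z$ gives (4).
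\end{proof}

We call such a group $V$ {\em exceptional}, and write $E=E(V)$. An exceptional group lies in $T^4$ and is determined by any one of its involutions. By (3), each wall contains all exceptional groups but at most one. Hence distinct exceptional groups generate their direct product.

\section{Classical roots}\label{classical}

\begin{prop}\label{lie}
Let $A\in\cA(z)$ be classical. Then every conjugate of $A^2$ lies in $T$. The lines of the big roots belonging to $A$ lie in a component $\cM$ of $\cF$. This is the fusion system of a quasisimple group of Lie type over a field of odd order, and $A$ is $\cM$-conjugate into a fundamental subgroup.
\end{prop}

\begin{proof}
By \ref{r-comp} we can assume $z$ fully centralized. Let $A=A_1,\dots,A_n$ be the $C_W(z)$-conjugates of $A$. By Corollary~\ref{frames}, the Rank One Theorem applies to the $A_i/\gen z$ in $\cF_z$. Let $K_i$ be the preimage of $D_i$. It contains the lines of the big roots belonging to $A_i$. All involutions of $D_i$ are conjugate to the image of $v_i$, so $z$ is the only involution of $K_i$. Thus $K_i$ is generalized quaternion, with a cyclic subgroup $C_i\ge A_i$ of index two and order at least $2^8$.

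By \ref{r-comp} the $K_i$ are Sylow subgroups of components of $C_\cF(z)$, so they commute. We also have:
\begin{itemize}
\item[($*$)] Let $P$ be conjugate to a non-trivial subgroup of $K_1$, with involution $y$. If $\theta\colon C_S(y)\to S$ takes $y$ to $z$, then $\theta(P)$ lies in some $K_j$.
\end{itemize}
If here $P$ is cyclic of order $8$ and $y\in T$, then $\theta(P)=A_j^2$ and $\theta(T)=T$, so $P\le T$. The first assertion now follows from the Rigidity Lemma.

We show that the conjugates of $K_1$ form a quaternion fusion packet, as defined in \ref{r-packet}. Axiom (Q1) is clear, and (Q2) and (Q4) follow from ($*$). For (Q3), by ($*$) it suffices to show that an element $g\in C_S(z)$, conjugate to an element of $K_1\smallsetminus\gen z$, normalizes every $K_i$.

There is a morphism $\theta$ on $\gen{g,z}$ with $\theta(g)$ in some $C_j$. If $|g|\ge8$ this is ($*$), and if $|g|=4$ we first move $g$ into $T$ by a morphism on $C_S(g)$. The involution $\theta(z)$ centralizes $v_j$, so it normalizes $C_j$ and centralizes $C_j^2$. It therefore centralizes the cyclic group $C=\gen{\theta(g)}C_j^2$. Take $\theta'\colon C_S(\theta(z))\to S$ with $\theta'\theta(z)=z$, and put $h=\theta'\theta(g)$.

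The group $\theta'(C)$ contains a conjugate of $A^2$, so its involution lies in $T$. By ($*$) it is then contained in a cyclic group normalized by $T$. Hence $[T,h,h]=1$, that is, $(a^h)^2=a\,a^{h^2}$ for $a\in T$. Since the $A_i/\gen z$ generate their direct product, $h$ cannot move any $A_i$. So $h$ normalizes every $K_i$. As $g$ is $C_\cF(z)$-conjugate to $h$, the last assertion of Theorem~\ref{one} shows that $g$ does too.

By \ref{r-comp}, $K_1$ lies in a component $\cM$ of $\cF$. The axioms are inherited by the $\cM$-conjugates of $K_1$, and Theorem~\ref{qfp} finishes the proof.
\end{proof}

\section{Exceptional roots}\label{sol}

In this section we prove the following.

\begin{prop}\label{solprop}
Let $V_1,\dots,V_n$ be a $W$-invariant set of exceptional subgroups. Then each $E_i=E(V_i)$ lies in a component of $\cF$ which is a Benson-Solomon system.
\end{prop}

Put $V=\prod V_i$, and write $u_i$ for the coordinates of $u\in V$.

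\begin{lemma}\label{spin}
Let $u\in V$ be fully centralized with $u_i\ne1$. Then $E_i$ lies in a component $\cM$ of $C_\cF(u)$ which is the fusion system of $\Spin_7(q)$ or $\Spin_8^-(q)$, with center $\gen{u_i}$. If $H$ is the $2$-part of its maximal torus (see \ref{r-lie}), then $E_i=\Omega_3(H)$ and $\Omega_8(H)\le T$ is homocyclic of exponent $2^8$. Every $\cF$-conjugate of $E_i$ is one of the $E_j$.
\end{lemma}

\begin{proof}
We work in $C_\cF(u)$, and start with a remark. Suppose that the line of a quaternionic root has its element $v$ of order $4$ in a component $\cM$. Then its reflection acts on $T\cap\cM$ as an $\cM$-morphism, and trivially on the part of $T$ in any other component. Indeed, by \ref{r-comp} and Lemma~\ref{basic}(2) we can assume that the reflection is induced by a conjugate of $v$. This conjugate lies in a component and inverts $v$, so it lies in $\cM$.

A wall containing $u$ contains all $u_j$, so $\gen{u_1,\dots,u_n}$ is normal in $C_\cF(u)$ by the Root Theorem. Consider the six groups $A_p=A(p,\gen{u_i,p})$, for $p\in V_i\smallsetminus\gen{u_i}$. Their roots are roots of $C_\cF(u)$. They are classical in $C_\cF(u)$, since a reflection fixing $u_i$ and $p$ normalizes $A_p$. So each lies in a component as in Proposition~\ref{lie}. The reflection for $p$ moves every involution of $V_i$ outside $\gen{u_i,p}$, so by the remark all six lie in one component $\cM$. Then $E_i$ lies in $\cM$, and $u_i$ is central in $\cM$.

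Let $\cM$ be the fusion system of $G$, with root system $\Psi$ as in \ref{r-lie}. The center of $G$ has even order, so $G$ is not of type $G_2$ or ${}^3D_4$. The $\cM$-conjugates of $A_p^2$ lie in $T$, so they commute. By \ref{r-lie} they correspond to the pairs of long roots of $\Psi$, and $\cM$ acts on the group which they generate as $W(\Psi)$. By the remark and Proposition~\ref{exc}, this group is a product of some of the $E_j$, with six of the conjugates in each factor, and $|W(\Psi)|\ge48$.

Now $W(\Psi)$ is transitive on long roots, and a reflection cannot interchange two $E_j$. So only $E_i$ occurs, and $\Psi$ has six pairs of long roots. This leaves the types $A_3$, $B_3$, $C_6$ and $BC_6$. The first has too small a Weyl group. In the last two the centers of the six fundamental subgroups generate a group of rank at least five, whereas here they generate $V_i$. So $\Psi=B_3$, and $G$ is of type $B_3(q)$ or ${}^2D_4(q)$ with non-trivial center. The group $H$ has rank three, and contains lines of order at least $2^8$ whose involutions generate $V_i$. This gives the claims about $H$.

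Finally let $\varphi(E_i)$ contain an involution $y\in T$. Take $\theta\colon C_S(y)\to S$ with $\theta(y)\in V_k$ fully centralized, and $w\in W$ with $w\theta(y)=\varphi^{-1}(y)$. Then $\theta\varphi w$ is a $C_\cF(\theta(y))$-morphism on $E_k$. By Propositions~\ref{lie} and \ref{exc}(4) its image lies in $T$, so $\varphi(E_i)\le T$. Now use the Rigidity Lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{solprop}]
We use induction on $n$. Choose involutions $z_i$ and four-groups $U_i$, with $z_i\in U_i\le V_i$, which are permuted by $S$. Put $z=\prod z_i$ and $U=\prod U_i$. Let $\cM_i$ be the component of $C_\cF(z)$ containing $E_i$, with Sylow subgroup $D_i$ and with $H_i$ as in Lemma~\ref{spin}. The $\cM_i$ generate their direct product, over $D=\prod D_i$.

{\em Step 1: An automorphism of order three.} By Proposition~\ref{exc}(1) some element of $W$ acts with order three on $U_i$ and trivially on the other $U_j$. As $U$ is normal in $S$, this action is induced by an element $\gamma_i\in\Aut_\cF(C_S(U))$ of odd order. For $j\neq i$ it centralizes $V_j$, and hence $E_j$.

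The components of $C_\cF(U)$ which do not centralize $E_i$ are the three components of $C_{\cM_i}(U_i)$, and $\gamma_i$ permutes them cyclically. So their Sylow subgroups have the same order, and $\cM_i$ is of type $\Spin_7(q)$ by \ref{r-sol}. We use the notation of \ref{r-sol}, with $Q_i=C_{D_i}(U_i)$ and $D_i=Q_i\gen{\tau_i}$.

{\em Step 2: Each $\gamma_j$ normalizes $H_i$ and $Q_i$.} Let $R=C_S(\prod E_j)$, so that $H_i=D_i\cap R$. Let $\Gamma$ be the group of $\cF$-automorphisms of $R$ centralizing $V_j$ for all $j\ne i$. It contains $\gamma_i|_R$ and induces $\GL(V_i)$. Let $2^a$ be the exponent of $H_i$, and put $\pi(g)=g^{2^{a-1}}$.

The stabilizer of $z_i$ in $\Gamma$ lies in $C_\cF(z)$, so it normalizes $H_i$. The stabilizer of $U_i$ is generated by $\gamma_i$ and elements fixing $z_i$, so it normalizes $C_1C_2C_3=\{g\in H_i\mid\pi(g)\in U_i\}$. Translating by $\Gamma$ we obtain groups $H(p)$ and $H(\lambda)$, for the involutions $p$ and four-groups $\lambda$ of $V_i$, such that
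\[
H(\lambda)=\{g\in H(p)\mid\pi(g)\in\lambda\}\quad\text{whenever }p\in\lambda .
\]
Any two involutions $p,p'$ lie in a four-group, so the set $\{g\in H(p')\mid\pi(g)=p\}$ does not depend on $p'$. As $p$ varies these sets generate $H(p')$. Hence all $H(p')$ coincide, and $\Gamma$ normalizes $H_i$. For $j\neq i$, the element $\gamma_j$ normalizes $\Gamma$ and $C_1C_2C_3$, whose $\Gamma$-translates generate $H_i$. The step follows, since $Q_i=H_iK_1K_2K_3$.

{\em Step 3: Uniqueness of $\gamma_i$.} Put $Q=\prod Q_j$, a normal subgroup of $S$ with center $U$. An automorphism of $Q_j$ of odd order which normalizes $H_j$ and centralizes $U_j$ is trivial, since it centralizes the self-centralizing normal subgroup $H_j$. So $\gamma_i$ is trivial on $Q_j$ for $j\ne i$. Also, the kernel $N$ of $\Out_\cF(Q)\to\Aut(U)$ is a $2$-group, and is therefore induced by $C_S(U)$.

This group centralizes $D_i/Q_i$, so the class of $\tau_i$ centralizes $N$. So then does the class of $\tau_i\tau_i^{\gamma_i}$, and $N\gen{\gamma_i}\cong N\times\Z/3$. Thus the class of $\gamma_i$ in $\Out(Q)$ is determined up to inversion by $U_i$, and it is inverted by $\tau_i$. Let $\cL_i$ be the fusion system over $D_i$ generated by $\cM_i$ and $\gamma_i|_{Q_i}$.

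{\em Step 4: $\cL_i\cong\Sol(q)$.} We drop the index $i$ in this step. Recall that $\Sol(q)$ is generated by $\cM$ and an automorphism $\gamma_0$, which we can take to agree with $\gamma$ on $U$. The dependence of this amalgam on the choice of gluing is analyzed in \cite{LO,AC}; we compare the two gluings directly.

Let $G\le\Aut(H)=\GL_3(\Z/2^a)$ be generated by $\gamma$ and $W_\cM=\Aut_\cM(H)$. Its elements extend to morphisms centralizing the other $V_j$. So those which are trivial on $V$ lie in $C_\cF(z)$, and normalize $W_\cM$. Their commutators with $W_\cM$ lie in $\{\pm1\}$ and have determinant $1$, so they centralize $W_\cM$. As $\End_{\Sigma_4}(V)=\F_2$, they are scalars. A scalar of determinant $1$ is trivial, so $G\cap\SL_3$ maps isomorphically onto $\GL(V)$.

We thus have two lifts of $\GL(V)$ to $\GL_3(\Z/2^a)$, one containing $\gamma$ and one containing $\gamma_0$, which agree on $\Sigma_4$. If they agree modulo $2^k$, their difference modulo $2^{k+1}$ is a $1$-cocycle with values in $\End(V)$ which vanishes on $\Sigma_4$. As $\Sigma_4$ has odd index, it is the coboundary of an element of $\End_{\Sigma_4}(V)$, and so it is zero. Hence the lifts are equal. On $H$, therefore, $\gamma\gamma_0^{-1}$ is an element of $W_\cM$ centralizing $U$, and so is induced by $Q$.

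Let $\Delta\le\Out(Q)$ consist of the classes of automorphisms which centralize $H$ and normalize each $K_j$. We have shown that $\gamma\in\Delta\gamma_0$. Such an automorphism multiplies the elements of $K_j\smallsetminus C_j$ by some $c_j\in C_j$, and is determined by $(c_1,c_2,c_3)$. It is inner exactly when the $c_j$ are all squares or all non-squares. The diagonal automorphism $d$ of $\cM$ gives a non-trivial element of $\Delta$ fixed by $\tau$. So $\Delta\cong(\Z/2)^2$ and $\Delta\gen{\gamma_0,\tau}\cong\Sigma_4$. In this group the elements of $\Delta\gamma_0$ inverted by $\tau$ are $\gamma_0$ and $d\gamma_0d^{-1}$. Hence $\cL$ is $\Sol(q)$ or its image under $d$.

{\em Step 5: Toral pairs.} Let $X$ be the set of conjugates of involutions in $\bigcup V_i$. We claim:
\begin{itemize}
\item[($*$)] If $x\in X$ and $\gen{x,u}$ is toral for one involution $u\in V$, then $\gen{x,u'}$ is toral for all $u'\in C_V(x)$.
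\end{itemize}
If $n=1$ we can assume $u=z$. Then $x\in D_1$, and ($*$) holds because $\cL_1$ has a single class of involutions and of four-groups.

Let $n>1$, and assume $u$ fully centralized. The $V_j$ with $u_j=1$ remain exceptional in $C_\cF(u)$. So by Lemma~\ref{spin} and induction, each $E_j$ lies in a component of $C_\cF(u)$, of spin type if $u_j\ne1$ and of Benson-Solomon type otherwise. These components are distinct, as one sees from their centers and $2$-ranks. Since $x$ is toral in $C_\cF(u)$, it lies in one of them, say the $i$th, and it centralizes the other $E_j$. If $u_i=1$ we argue inside that component as for $n=1$.

If $u_i\ne1$, pick $j\neq i$. Since conjugates of $E_j$ lie in $T$, the group $\gen{x,E_j}$ is toral, so we can start again with $u\in V_j$. If $x$ now lies in a Benson-Solomon component we are done. Otherwise it lies in the $j$th component. It then centralizes all the $E_k$, and $\gen{x,V}$ is toral. This proves ($*$).

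{\em Step 6: $X$ is the set of involutions in $\bigcup D_i$.} Call $x\in X$ {\em bad} if $\gen{x,u}$ is toral for no involution $u\in V$. Suppose $x$ is bad, and take $\varphi\colon C_S(x)\to S$ with $\varphi(x)\in V_k$. No involution $u\in C_V(x)$ has $\varphi(u)$ centralizing $E_k$, since $\gen{\varphi(u),E_k}$ would be toral. The $2$-subgroups of $\Aut(E_k)=\GL_3(\Z/8)$ have exponent at most $16$. So $x$ centralizes no element of order $32$ in $\prod_j\Omega_8(H_j)$. It therefore inverts the $16$th powers in this group, and in particular every $E_j$.

Now $x$ centralizes $U_1$. For each involution $u\in U_1$, the element $\varphi(u)\in X$ is bad by ($*$), as $\gen{\varphi(u),\varphi(x)}$ is not toral. So all three involutions of $\varphi(U_1)$ invert $E_1$, which is absurd. Hence no $x\in X$ is bad. By ($*$) every $\gen{x,z}$ is toral, so $x$ lies in some $D_i$. The opposite inclusion holds by Step 4.

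{\em Step 7: Conclusion.} The automorphism $\gamma_i$ of $Q$ commutes with the action of $D_j$ for $j\ne i$. By saturation it extends to an automorphism of odd order of $QC_S(Q)\prod_{j\ne i}D_j$. The extension sends $\tau_j$ to an element of $X$ acting on $Q$ as $\tau_j$ does, which lies in $D_j$ by Step 6. So it normalizes $D_j$, and then centralizes it. Hence $\prod\cL_i$ is contained in $\cF$.

We check the Product Criterion. Condition (a) is Step 6, and (b) holds since a wall contains all $V_i$ but at most one. An element of $\Aut_\cF(D)$ permutes the $E_i$, hence the $z_i$, and so lies in $C_\cF(z)$. It therefore permutes the $\cM_i$ and the $U_i$, and by Step 3 the $\cL_i$. The rest of (c) is \ref{r-comp}. So $\prod\cL_i$ is normal in $\cF$, and the $\cL_i$ are components.
\end{proof}

\section{Consequences of the main theorem}\label{consequences}

\begin{proof}[Proof of Theorem~\ref{sylow}]
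By Theorem~\ref{main} it suffices to show that $T=\Lambda/2^k\Lambda$ is the only abelian subgroup of its order. Let $A\le S$ be abelian with non-trivial image $\bar A$ in $P$, and let $m$ be the dimension of $[\Lambda\otimes\Q,\Omega_1(\bar A)]$. The group $\bar A$ acts faithfully on this space. A faithful representation of $\Z/2^j$ over $\Q_2$ has dimension at least $j$, so $|\bar A|\le2^m$. By averaging, some involution $g\in\bar A$ has a $(-1)$-eigenspace of dimension $l>m/2$. Then $|T:C_T(g)|\ge2^{(k-1)l}>2^m$, and $|A|\le|\bar A|\,|C_T(g)|<|T|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{space}]
For $\Sol(q)$ take $X=\DI(4)$, $\sigma=\psi^q$ and $Z=1$, by \cite[\S4]{LO}. Otherwise $B\cF$ is the $2$-completion of $BG$, for a simple group $G$ of Lie type in odd characteristic \cite{BLO,Ch}. Let $\tilde G$ be its universal version. By \cite[Thm.~12.2]{Fr} the $2$-completion of $B\tilde G$ is $BX^{h\sigma}$, with $X$ the $2$-completion of the corresponding simply connected compact Lie group. Now complete the principal fibration $BZ(\tilde G)\to B\tilde G\to BG$.
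\end{proof}

\section{Appendix: Results quoted from the literature}\label{app}

\begin{rec}[Normality]\label{r-normal}
A subgroup is normal in $\cF$ if and only if it has a central series whose terms are strongly closed. In particular an abelian subgroup is normal if and only if it is strongly closed \cite[I.4.6--7]{AKO}. A saturated subsystem $\cL$ over $D$ is {\em weakly normal} if $D$ is strongly closed, $\Aut_\cF(D)$ preserves $\cL$, and each morphism between subgroups of $D$ is an $\cL$-morphism followed by an element of $\Aut_\cF(D)$. Then $O^{2'}(\cL)$ is normal \cite{Cr}. So a weakly normal product of simple systems is normal.
\end{rec}

\begin{rec}[Components]\label{r-comp}
The following can be found in \cite[Chs.~8--10]{A11}. The components of $\cF$ generate a central product $E(\cF)$, which is normal and centralizes every normal subgroup of $\cF$. A morphism defined on a subgroup of $E(\cF)$ is an $E(\cF)$-morphism followed by an $\cF$-automorphism of the Sylow subgroup of $E(\cF)$, and such automorphisms permute the components. If $U$ is a fully normalized subgroup of $E(\cF)$, the components of $C_{E(\cF)}(U)$ are components of $C_\cF(U)$. If $z$ is a fully centralized involution, a component of $C_\cF(z)$ which contains $z$ is contained in a component of $\cF$; this is a case of $E$-balance.

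For $Z$ central in $\cF$, the components of $\cF/Z$ are the images of those of $\cF$. A central extension of the fusion system of a finite group is the fusion system of a central extension of that group \cite[\S6]{BCGLO}.
\end{rec}

\begin{rec}[Packets]\label{r-packet}
A {\em quaternion fusion packet} \cite{QFP} consists of $\cF$ and a set $\Omega$ of subgroups of $S$, closed under conjugacy, such that for $K,J\in\Omega$:
\begin{enumerate}
\item[(Q1)] $K$ is non-abelian with a unique involution $z(K)$, and $|K|=|J|$.
\item[(Q2)] If $K\ne J$ then $|K\cap J|\le2$.
\item[(Q3)] A conjugate of an element of $J\smallsetminus Z(J)$ which centralizes $z(K)$ normalizes $K$.
\item[(Q4)] If $z=z(K)=z(J)$, a $C_\cF(z)$-conjugate of an element of $K$ lies in $J$ or centralizes $J$.
\end{enumerate}
The {\em fundamental subgroups} of a group of Lie type in odd characteristic are the subgroups $\SL_2(q)$ attached to long roots, and in types $G_2$ and ${}^3D_4$ also the $\SL_2$-subgroups attached to short roots. We use the following special case of \cite[Thm.~1]{QFP}, the analog for fusion systems of the classical involution theorem \cite{A77}. The bound on the order serves only to exclude a few small examples.
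\end{rec}

\begin{thm}[Aschbacher]\label{qfp}
Let $(\cF,\Omega)$ be a quaternion fusion packet in which $\cF$ is quasisimple and $\Omega$ is a single conjugacy class of subgroups of order at least $2^9$. Then $\cF$ is the fusion system of a quasisimple group of Lie type over a field of odd order, and $\Omega$ consists of Sylow $2$-subgroups of fundamental subgroups.
\end{thm}

\begin{rec}[Groups of Lie type]\label{r-lie}
See \cite[\S4.10]{GLS} and \cite[\S5]{BMO}. Let $G$ be a group as in Theorem~\ref{qfp}, over $\F_q$ with $q\equiv\varepsilon\pmod 4$, $\varepsilon=\pm1$, and not of type $G_2$ or ${}^3D_4$. It has a maximal torus on whose lattice Frobenius acts as $\varepsilon q$ times a diagram automorphism. The normalizer of this torus contains a Sylow $2$-subgroup. It acts on the torus as $W(\Psi)$, where $\Psi$ is the irreducible root system obtained by folding along that automorphism.

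Each pair of long roots of $\Psi$ determines a fundamental subgroup, and in it a cyclic subgroup of order $8$ of the torus. Since Cartan integers have absolute value at most $3$, these cyclic groups are distinct and their common centralizer is the torus. Hence, if all their conjugates in the Sylow subgroup commute, there are no further conjugates there, and $G$ induces $W(\Psi)$ on the group they generate.
\end{rec}

\begin{rec}[$\Spin_7(q)$ and $\Sol(q)$]\label{r-sol}
See \cite{LO,AC}, and \cite[\S2]{LS} for a summary. Let $\cM$ be the fusion system of $\Spin_7(q)$ over $D$, and let $2^{a+1}\geq16$ be the $2$-part of $q^2-1$. The group $D$ has $2$-rank four, a center $\gen z$ of order two, and a unique normal four-group $U$, into which all involutions are conjugate. The $2$-part $H\cong(\Z/2^a)^3$ of the maximal torus is normal and self-centralizing in $D$. We have $\Aut_\cM(H)=\{\pm1\}\times\Sigma_4$, where $\Sigma_4$ acts with determinant $1$ and is the stabilizer of $z$ in $\GL(\Omega_1(H))$.

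The system $C_\cM(U)$ has three components of type $\SL_2(q)$, whose centers are generated by the three involutions of $U$. (For $\Spin_8^-(q)$ the types are $\SL_2(q)$, $\SL_2(q)$ and $\SL_2(q^2)$.) Let $K_1,K_2,K_3$ be their Sylow subgroups, with $z\in K_3$, and $C_j=K_j\cap H\cong\Z/2^a$. The group $C_1C_2C_3$ has index two in $H$, and $[K_j,h]=C_j$ for each $j$ and each $h\in H$ outside it. We have $Q=C_D(U)=HK_1K_2K_3$ and $D=Q\gen\tau$, for an involution $\tau$ interchanging $K_1$ and $K_2$. There is a diagonal automorphism $d$ of $\cM$ which centralizes $H$, $K_1$ and $K_2$ and has $[K_3,d]=C_3$.

The system $\Sol(q)$ is saturated and simple, with one class of involutions and one class of four-groups. It is generated by $\cM$ and an automorphism $\gamma_0$ of $Q$ of order three, which permutes the $K_j$ cyclically, normalizes $H$, and is inverted by $\tau$. It induces $\{\pm1\}\times\GL_3(\F_2)$ on $H$.
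\end{rec}

\end{document}
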